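\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\phi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\bar}{\overline}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
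\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Nm}{N}

\begin{document}

\title{Almost every fibre of an elliptic surface can gain rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the $2^\infty$-Selmer corank is at most $1$ for 100\% of the twists of a typical elliptic curve over $\QQ$ by the rational values of a quadratic polynomial. Together with the recent Selmer converse theorem, this yields an elliptic surface with no non-zero section on which 100\% of the rational fibres have rank $1$.
\end{abstract}

\maketitle

\section{Introduction}

We study the variation of the Mordell--Weil rank in the families of elliptic curves
\begin{equation}\label{eq:family}
g(t)y^2=f(x),
\end{equation}
where $E:y^2=f(x)$ is an elliptic curve over $\QQ$ and $g\in\QQ[t]$ is separable of degree $1$ or $2$. The rank over $\QQ(t)$ is $0$, because every map from the conic $s^2=g(t)$ to $E$ is constant. We shall see that almost every fibre can nonetheless have infinitely many rational points. Rational numbers $t=a/b$, in lowest terms, are always ordered by the height $\max\{|a|,|b|\}$.

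\begin{theorem}\label{t:main}
For 100\% of $t\in\QQ$, the elliptic curve
$$
11(1+t^2)y^2=x^3-4x^2+16
$$
has rank $1$ over $\QQ$.
\end{theorem}

The problem of exhibiting such a surface goes back to Cassels and Schinzel \cite{CS}. They found a family of generic rank $0$ in which the parity conjecture forces every fibre to have positive rank. Further examples are discussed by Rohrlich \cite{Roh} and by Conrad, Conrad and Helfgott \cite{CCH}, and over $\QQ$ they all depend on the parity conjecture. Geometric constructions of Salgado \cite{Sal} and Loughran and Salgado \cite{LS} show, for many rational elliptic surfaces, that the rank jumps on a set of fibres which is infinite, or even not thin. They do not produce a positive proportion. To the best of our knowledge, no elliptic surface over $\QQ$ was known to have a rank jump at 100\% of $t\in\QQ$.

Write $E^d$ for the quadratic twist of $E$ by $d\in\QQ^*$, and $r(d)$ for the $\ZZ_2$-corank of $\Sel_{2^\infty}(E^d)$. Much more is known when $d$ runs over all the integers. Kriz and Li \cite{KL} obtained a positive proportion of twists of rank $1$ when $E$ has a rational $3$-isogeny, and Smith \cite{Sm1,Sm2} has proved that $r(d)\leq 1$ for 100\% of $d\in\ZZ$, for every $E$. The integers $11(a^2+b^2)$ have density zero, however, and Smith's bounds would allow all of them to be exceptional. The analogous difficulty for class groups was overcome by Koymans and Pagano \cite{KP} in their work on the negative Pell equation.

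We call $E$ \emph{admissible} if $E(\QQ)[2]=0$ and some $\sigma\in\Gal(\bar\QQ/\QQ)$ interchanges the two vectors of a basis of the Tate module $T_2E$. If $E$ has negative discriminant then complex conjugation is such an element. Curves with surjective $2$-adic representation are also admissible, so that almost all elliptic curves are. Most of the paper is devoted to the following result.

\begin{theorem}\label{t:selmer}
Let $E/\QQ$ be admissible and let $g\in\QQ[t]$ be separable of degree $1$ or $2$. Then $r(g(t))\leq 1$ for 100\% of $t\in\QQ$.
\end{theorem}

To pass from Selmer groups to rational points we use the case $p=2$ of \cite[Thm.~1.1]{OA}.

\begin{theorem}[Selmer converse]\label{t:converse}
If the $2^\infty$-Selmer group of an elliptic curve over $\QQ$ has corank $r\in\{0,1\}$, then the analytic rank and the Mordell--Weil rank are both equal to $r$, and the Tate--Shafarevich group is finite.
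\end{theorem}

It follows that, for admissible $E$, 100\% of the fibres of \eqref{eq:family} have rank $0$ or $1$, according to their root number. This proves the density conjecture for these surfaces (see \cite{CCH} for a discussion of that conjecture). Theorem \ref{t:main} is a case in which the root number is always $-1$.

\begin{remark}
The source \cite{OA} is a recent preprint. It plays no part in the proof of Theorem \ref{t:selmer}. Without it, we obtain Theorem \ref{t:main} with ``$2^\infty$-Selmer corank'' in place of ``rank''. We do not prove that \emph{every} fibre has positive rank.
\end{remark}

Our proof varies a bounded number of large prime factors $q_1,\dots,q_k$ of $d$, chosen to be inert in the cubic field defined by $f$. In \S\ref{s:selmer} we realise $\Sel_{2^K}(E^d)$ as the kernel of a matrix whose entries modulo $2^{j+1}$ behave like polynomials of degree $j$ in the $q_i$. We then express their $j$th differences by means of Hecke characters. In \S\ref{s:box} a large sieve shows that the entries are equidistributed, and a first moment bounds the kernel. The estimate is uniform in the remaining part of $d$, and it needs no information on the distribution of $2$-Selmer ranks. This is what allows us to treat a sparse family in \S\ref{s:count}.

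The strategy of taking iterated differences of Selmer pairings over boxes of twists, and then finding cancellation in a bilinear sum, is Smith's \cite{Sm1}, although we do not use his theorems. Twisting by primes that are inert in the cubic field appears in Mazur and Rubin \cite{MR} and in \cite{KL}. The resulting first differences of the Cassels--Tate pairing were studied by Smith \cite{Sm0} and Morgan \cite{Mor}, and Lemma \ref{lem:hecke} is a calculation of the same kind over a group ring. Our auxiliary primes are those of the theory of Kolyvagin systems \cite{KS}. Group rings have been used to interpolate twists by Kriz and Nordentoft \cite{KN}, and vector spaces of quadratic twists feature in the work of Burungale and Tian \cite{BT} on the $2$-converse.

\section{The family of twists and its Selmer groups}\label{s:selmer}

Put $G=\Gal(\bar\QQ/\QQ)$ and fix a decomposition group $G_v$ at each place $v$. Let $E$ be admissible, of conductor $N_E$. The image of $G$ on $E[2]$ contains elements of orders $2$ and $3$, so it is $\mathrm{GL}_2(\FF_2)$. Quadratic characters are written additively, and $\chi_a:G\to\FF_2$ is the character of $\QQ(\sqrt a)$.

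Fix $K\geq 3$ and $\delta>0$. Let $B$ be large and put $\cL=\log B$. In \S\S\ref{s:selmer}--\ref{s:box}, implied constants and the small constant $c>0$ may depend on $E$, $K$ and $\delta$.

\subsection{Silent primes}

We call a prime $q\nmid 2N_E$ \emph{silent} if $\Frob_q$ has order $3$ on $E[2]$. In this case $\HH^0(\QQ_q,E[2])=0$. Local duality, the Euler characteristic formula and induction on the length then give
\begin{equation}\label{eq:silent}
\HH^i(\QQ_q,A)=0\quad (i=0,1,2)
\end{equation}
for every finite $G_q$-module $A$, ramified or not, whose composition factors are all isomorphic to $E[2]$. We shall also use the fact that
\begin{equation}\label{eq:inf}
\HH^1(\Gal(L/\QQ),E[2])=0
\end{equation}
whenever $L$ is the compositum of $\QQ(E[2])$ with a multiquadratic field. Indeed, this Galois group has a normal subgroup of order $3$ which fixes no non-zero vector.

Let $Z$ be the finite group of classes in $\HH^1(\QQ,E[2])$ that vanish over $\QQ(E[2^K])$. A square-free integer $m$ is said to be \emph{good} if $|m|\leq B^2$, if $\omega(m)\leq\cL^{1/4}$, and if each non-zero $z\in Z$ is locally non-zero at some prime $p\mid m$ with $p\nmid 2N_E$.

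Fix a good $m$, and let $S$ consist of $\infty$ and the primes dividing $2N_Em$. We consider the integers $d$ obtained by multiplying $m$ by distinct silent primes outside $S$, and we fix the class of $d$ in $\QQ_v^*/\QQ_v^{*2}$ for every $v\in S$. Identify $T_d=E^d[2^K]$ with the group $E[2^K]$, with Galois action twisted by $(-1)^{\chi_d}$. For $v\in S$, the $G_v$-module $T_d$ and the Kummer images
$$
\cK_v\subset\HH^1(\QQ_v,T_d),\qquad \bar\cK_v\subset\HH^1(\QQ_v,E[2])
$$
do not depend on $d$. Each is its own orthogonal complement for the local Tate pairing. Moreover, $\bar\cK_v$ is the preimage of $\cK_v$ under the map induced by $E[2]\subset T_d$, and it is the image of $\cK_v$ under the \emph{reduction} map induced by $2^{K-1}:T_d\to E[2]$. Outside $S$, the Selmer condition is vacuous at silent primes and is the unramified condition at all the others. In particular $\Sel_2(E^d)$ does not depend on $d$. Its elements are unramified outside $S$, so that its dimension is $O(\#S)$.

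\begin{lemma}\label{lem:aux}
There is a set $\Sigma$ of $s\ll\cL^{1/4}$ primes $\ell\notin S$, each with $\log\ell\ll\cL$ and with $\Frob_\ell$ conjugate to $\sigma$ on $E[2^K]$, such that $\Sel_2(E^d)$ injects into $\bigoplus_{\ell\in\Sigma}\HH^1(\QQ_\ell,E[2])$.
\end{lemma}

\begin{proof}
It suffices to find one such prime at which a given non-zero $z\in\Sel_2(E^d)$ is locally non-zero. For $p\mid m$ with $p\nmid 2N_E$, the group $\bar\cK_p$ contains no non-zero unramified class \cite[Lemma~2.11]{MR}. Since $m$ is good, it follows that $z\notin Z$. Hence a cocycle representing $z$ restricts to a non-zero equivariant homomorphism on $\Gal(\bar\QQ/\QQ(E[2^K]))$, which must map onto $E[2]$. We may therefore choose $h$ in this group with $z(h\sigma)\notin(\sigma-1)E[2]$.

Let $L$ be the Galois field generated by $E[2^K]$, the field cut out by $z$, and the square root of the product of the primes in $S$. It is ramified at every prime of $S$, it has bounded degree, and its discriminant $D_L$ satisfies $\log|D_L|\ll\cL$. By Lagarias, Montgomery and Odlyzko \cite{LMO}, every conjugacy class of $\Gal(L/\QQ)$ is the Frobenius class of an unramified prime $\ell\leq|D_L|^{O(1)}$. We take the class of $h\sigma$.
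\end{proof}

We now also fix the square class of $d$ at each $\ell\in\Sigma$, and we write $\cD$ for the resulting set of integers $d$. Let $\cX$ be the group of quadratic characters which vanish on $G_v$ for all $v\in S\cup\Sigma$ and are ramified only at silent primes. It acts on $\cD$ by multiplication modulo squares, and we denote this action by $d*\chi$.

For $\ell\in\Sigma$, Frobenius acts on $T_d$ as a conjugate of $\pm\sigma$. With either sign, $T_d$ is induced from the trivial module $\ZZ/2^K$ over the unramified quadratic extension $k_\ell$ of $\QQ_\ell$. Since $\ell\equiv-1\bmod{2^K}$, the group $\HH^1(\QQ_\ell,T_d)=\Hom(k_\ell^*,\ZZ/2^K)$ is free of rank $2$. Thus
$$
P=\bigoplus_{\ell\in\Sigma}\HH^1(\QQ_\ell,T_d)
$$
is a free $\ZZ/2^K$-module of rank $2s$, independent of $d\in\cD$. The sum $\langle\,,\rangle$ of the local Tate pairings is perfect on $P$. The unramified classes form a free submodule $U$ of rank $s$, with $U^\perp=U$.

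Reduction identifies $\bar P=P/2P$ with $\bigoplus_\ell\HH^1(\QQ_\ell,E[2])$, compatibly with the pairings. The pairing on $\bar P$ is alternating. Indeed, on each summand it is the Hilbert symbol of $k_\ell$, since $\Gal(k_\ell/\QQ_\ell)$ acts trivially on square classes, and $-1$ is a square in $k_\ell$.

Let $\bar W\subset\bar P$ be the image of the $2$-Selmer group with the conditions at $\Sigma$ removed. That group injects into $\bar P$ by Lemma \ref{lem:aux}, and $\bar W^\perp=\bar W$ by Poitou--Tate duality \cite[Thm.~2.3.4]{KS}. We can write $\bar P$ as an orthogonal sum of planes, each of which meets both $\bar U$ and $\bar W$ in a line. A plane over $\FF_2$ contains three lines, so there is a Lagrangian subspace $\bar V$ with
$$
\bar V\cap\bar U=\bar V\cap\bar W=0.
$$
We lift a basis of $\bar V$ to obtain a free submodule $V$ with $P=U\oplus V$.

\subsection{Interpolation over a group ring}

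Given $\chi_1,\dots,\chi_j\in\cX$, put
$$
\Lambda_j=(\ZZ/2^K)[\gamma_1,\dots,\gamma_j]/(\gamma_i^2-1),\qquad
R_j=\Lambda_j/2\Lambda_j=\FF_2[\ve_1,\dots,\ve_j]/(\ve_i^2),
$$
where $\ve_i=\gamma_i-1$. We let $g\in G$ act on these rings as multiplication by $\prod_i\gamma_i^{\chi_i(g)}$. For $v\in S\cup\Sigma$ we have $\HH^1(\QQ_v,T_d\otimes\Lambda_j)=\HH^1(\QQ_v,T_d)\otimes\Lambda_j$. A class in $\HH^1(\QQ,T_d\otimes\Lambda_j)$ is called \emph{relaxed} if it lies in $\cK_v\otimes\Lambda_j$ at each $v\in S$ and is unramified at each non-silent prime outside $S\cup\Sigma$. We make the same definition for $E[2]\otimes R_j$, using $\bar\cK_v$.

\begin{lemma}\label{lem:lift}
For each $x\in U$ there is a unique relaxed class in $\HH^1(\QQ,T_d\otimes\Lambda_j)$ whose localisation at $\Sigma$ lies in $x+V\otimes\Lambda_j$. Likewise, there is a unique relaxed class in $\HH^1(\QQ,E[2]\otimes R_j)$ whose localisation lies in $\bar x+\bar V\otimes R_j$.
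\end{lemma}

\begin{proof}
We prove the first statement, the second being the same argument with $2$ in place of $2^K$. We claim that localisation, followed by projection along $V\otimes\Lambda_j$, is a bijection from the relaxed classes to $U\otimes\Lambda_j$.

If the kernel is non-zero then it contains a non-zero class killed by the maximal ideal $\mathfrak m=(2,\ve_1,\dots,\ve_j)$. These generators give an exact sequence
$$
0\to E[2]\to T_d\otimes\Lambda_j\to(T_d\otimes\Lambda_j)^{j+1},
$$
where the first map is $a\mapsto a\otimes\prod_i(1+\gamma_i)$. No subquotient of these modules has non-zero $G$-invariants, so our class comes from some $z\in\HH^1(\QQ,E[2])$. Now $z$ lies in $\bar\cK_v$ for $v\in S$, it is unramified outside $S\cup\Sigma$, and its localisation at $\Sigma$ lies in $\bar V$. As $\bar V\cap\bar W=0$, we conclude that $z=0$. Hence the map is injective.

The Weil pairing, combined with the coefficient of the identity element in a product in $\Lambda_j$, makes $T_d\otimes\Lambda_j$ self-dual. The local conditions outside $\Sigma$ are their own orthogonal complements. By Poitou--Tate duality, the same is true of the image of the relaxed classes in $P\otimes\Lambda_j$. This image therefore has the same order as $U\otimes\Lambda_j$, which proves the claim.
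\end{proof}

We refer to these classes as the \emph{lifts} of $x$. By uniqueness they are compatible with reduction, and with the specialisations $\gamma_i\mapsto\pm1$. When $j=0$ we write the localisation of the lift as $x+\phi_d(x)$. This defines a linear map $\phi_d:U\to V$ such that
\begin{equation}\label{eq:kernel}
\ker\phi_d\cong\Sel_{2^K}(E^d)=\Sel_{2^\infty}(E^d)[2^K].
\end{equation}

Fix $x,y\in U$ and put
$$
F(d)=\langle\phi_d(x),y\rangle\in\ZZ/2^K.
$$
Pairing the localisation of the lift of $x$ to $T_d\otimes\Lambda_j$ with $y$ gives an element $\sum_Ic_I\prod_{i\in I}\ve_i$ of $\Lambda_j$, where $I$ runs over the subsets of $J=\{1,\dots,j\}$. For $\mathbf w\in\{0,1\}^j$, the specialisation $\gamma_i\mapsto(-1)^{w_i}$ sends $\ve_i$ to $-2w_i$. It sends our element to $F(d*\sum_iw_i\chi_i)$. Hence
\begin{equation}\label{eq:diff}
\sum_{\mathbf w\in\{0,1\}^j}(-1)^{w_1+\dots+w_j}F\Big(d*\sum_iw_i\chi_i\Big)=2^jc_J.
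\end{equation}
We define the symbol
$$
[\chi_1,\dots,\chi_j]=c_J\bmod 2.
$$
It can be computed from the lift of $x$ to $E[2]\otimes R_j$, and so it does not depend on $d\in\cD$. Since $V$ is dual to $U$, the case $j=1$ shows that
\begin{equation}\label{eq:theta}
\phi_{d*\chi}\equiv\phi_d+\theta(\chi)\bmod 4,
\end{equation}
for a map $\theta:\cX\to\Hom(U,V/4V)$ which is independent of $d$, and is therefore a homomorphism.

\subsection{Calculation of the symbol}

The next result shows that the symbol behaves like a quadratic residue symbol in its last two arguments.

\begin{lemma}\label{lem:hecke}
Let $2\leq j\leq K-1$. Assume that $\bar x,\bar y$ are linearly independent, and that $\chi_1,\dots,\chi_{j-2}\in\cX$ are linearly independent. Let $S'$ be the union of $S\cup\Sigma$ with the primes at which these characters ramify. Then there exist a number field $M$ of degree $O(1)$, unramified outside $S'$, a prime ideal $\fq$ of $M$ of norm $q$ for each silent $q\notin S'$, and a subgroup $\cX_0\subset\cX$ of index at most $2^s$, with the following property. For each $\chi\in\cX_0$ there is a character $\psi_\chi:\Gal(\bar\QQ/M)\to\FF_2$ such that:
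\begin{enumerate}
\item for $p\notin S'$, the character $\psi_\chi$ ramifies at some prime above $p$ if and only if $\chi$ ramifies at $p$;
\item $\psi_\chi$ is unramified at each $\fq$, and if $\chi'\in\cX$ is unramified at $S'$ then
$$
[\chi_1,\dots,\chi_{j-2},\chi,\chi']=\sum_{q\text{ ramified in }\chi'}\psi_\chi(\Frob_\fq).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
All the modules below are killed by $2$, so we ignore signs. We write $\partial$ for the coboundary.

\medskip
\emph{The field $M$.}
Let $A=E[2]\otimes R_{j-2}$. Extend the Weil pairing bilinearly over $R_{j-2}$ and take the coefficient of $\ve_1\cdots\ve_{j-2}$. This gives a perfect $G$-invariant pairing $b:A\times A\to\FF_2$. Fix cocycles $X,Y:G\to A$ representing the lifts of $x$ and $y$, and let $G$ act on the set $A\times A$ by
$$
g(u,w)=(gu+X(g),\,gw+Y(g)).
$$

We claim that this action is transitive. Let $L$ be the field cut out by $E[2]$ and $\chi_1,\dots,\chi_{j-2}$. Every non-zero element of $\cX$ ramifies outside $S$, whence $\Gal(L/\QQ)=\mathrm{GL}_2(\FF_2)\times(\ZZ/2)^{j-2}$. The image of $\Gal(\bar\QQ/L)$ under $(X,Y)$ is a $G$-stable subgroup of $A\times A$, and so it is an $R_{j-2}$-submodule. Suppose that its image in $E[2]\times E[2]$ is proper. Since $E[2]$ is absolutely irreducible, a non-trivial $\FF_2$-linear combination of the lifts of $x,y$ to $E[2]$ then vanishes over $L$. This contradicts \eqref{eq:inf} and the independence of $\bar x,\bar y$. The claim now follows from Nakayama's lemma.

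Let $\Gamma=\{g\in G:X(g)=Y(g)=0\}$ be the stabiliser of $(0,0)$, and let $M$ be its fixed field. It has degree $(\#A)^2$ and is unramified outside $S'$. By \eqref{eq:silent}, each decomposition group $D$ at a silent prime $q$ has a unique fixed point in $A\times A$. By transitivity, we can move this point anywhere we please by conjugating $D$. In particular some conjugate of $D$ lies in $\Gamma$, and this defines a prime $\fq$ of $M$ of degree $1$.

\medskip
\emph{The subgroup $\cX_0$.}
Given $\chi\in\cX$, take $\chi_{j-1}=\chi$ and $\ve=\ve_{j-1}$, and put $A'=E[2]\otimes R_{j-1}=A\oplus\ve A$. Define $b'$ on $A'$ in the same way as $b$, so that
$$
b'(u+\ve u_1,w+\ve w_1)=b(u,w_1)+b(u_1,w).
$$
The lifts of $x,y$ to $A'$ are represented by cocycles $X'=X+\ve X_\chi$ and $Y'=Y+\ve Y_\chi$. The cocycle condition for $X'$ reads $\partial X_\chi=\chi\cup X$. By the uniqueness in Lemma \ref{lem:lift}, the localisations of $X_\chi$ and $Y_\chi$ at $\Sigma$ are therefore additive in $\chi$.

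Consider the class of $X'\cup Y'$ in $\HH^2(\QQ,\FF_2)=\mathrm{Br}(\QQ)[2]$, formed using $b'$. It vanishes at every place outside $\Sigma$, since the local conditions there are isotropic. Its invariant at $\ell\in\Sigma$ is $\inv_\ell(X\cup Y_\chi+X_\chi\cup Y)$, which is additive in $\chi$. We let $\cX_0$ be the common kernel of these $s$ homomorphisms. For $\chi\in\cX_0$ there is then a continuous cochain $\Psi:G\to\FF_2$ with
$$
\partial\Psi=X'\cup Y'.
$$

\medskip
\emph{Normalisation of $\Psi$.}
The last identity means that
$$
g(a,w)=\big(a+\Psi(g)+b'(X'(g),gw),\;gw+Y'(g)\big)
$$
defines an action of $G$ on $\FF_2\times A'$. This is a double cover of the $G$-set $A'$, with action $w\mapsto gw+Y'(g)$. Let $D$ be a decomposition group at a prime $p\notin S\cup\Sigma$.

If $p$ is not silent, then the inertia group acts trivially on $A'$, and $X',Y'$ vanish on it. It acts on each fibre of the cover through the restriction of $\Psi$, which is a character.

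If $p$ is silent, then by \eqref{eq:silent} there are unique $u_D,w_D\in A'$ with $X'=\partial u_D$ and $Y'=\partial w_D$ on $D$. The point $w_D$ is the unique fixed point of $D$ in $A'$. The group $D$ acts on the fibre above it through the character
\begin{equation}\label{eq:PsiD}
\Psi_D(g)=\Psi(g)+b'(u_D,Y'(g)).
\end{equation}

In both cases the resulting character of the inertia group is trivial for all but finitely many $p$. Its description in terms of the cover shows that its triviality does not depend on the choice of $D$. For each odd $p$ we are free to add to $\Psi$ the quadratic character of conductor $p$. We may thus assume that all these characters of inertia groups are trivial.

\medskip
\emph{The character $\psi_\chi$.}
On $\Gamma$ the cocycles $X',Y'$ take values in $\ve A$, which is isotropic for $b'$. Hence the restriction $\psi_\chi$ of $\Psi$ to $\Gamma$ is a homomorphism.

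Let $p\notin S'$, so that every inertia group at $p$ lies in $\Gamma$. If $\chi$ is unramified at $p$ then $Y'$ vanishes on these groups, and so does $\Psi$, by our normalisation. Suppose instead that $\chi$ ramifies at $p$, which is then silent. An element $\tau$ of the inertia group of $D$ with $\chi(\tau)=1$ acts on the module $A'$ as $1+\ve$. Thus $Y'(\tau)=\ve w_D$, and \eqref{eq:PsiD} gives
$$
\psi_\chi(\tau)=b'(u_D,\ve w_D)=b(u,w),
$$
where $(u,w)=(u_D,w_D)\bmod\ve$ is the fixed point of $D$ in $A\times A$. We can choose $D$ so that $b(u,w)=1$. This proves (1).

Next, if $D\subset\Gamma$ is a decomposition group at a silent prime $q\notin S'$, then $u_D\in\ve A$. It follows that
\begin{equation}\label{eq:agree}
\Psi_D=\psi_\chi|_D.
\end{equation}
In particular $\psi_\chi$ is unramified at $\fq$.

\medskip
\emph{Reciprocity.}
Take $\chi_j=\chi'$ and represent the lift of $x$ to $E[2]\otimes R_j=A'\oplus\ve_jA'$ by $X'+\ve_j\eta$. Then $\partial\eta=\chi'\cup X'$, so that
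$$
\zeta=\eta\cup Y'+\chi'\cup\Psi
$$
is a $2$-cocycle with values in $\FF_2$. Its local invariants sum to zero, and we proceed to calculate them.

At $v\in S\cup\Sigma$ the character $\chi'$ vanishes. For $v\in S$ both $\eta$ and $Y'$ lie in $\bar\cK_v\otimes R_{j-1}$, and the invariant is $0$. At $\Sigma$ the localisation of $\eta$ lies in $\bar V\otimes R_{j-1}$, and that of $Y'$ lies in $\bar y+\bar V\otimes R_{j-1}$. Since $\bar V$ is isotropic, the invariants at $\Sigma$ add up to the coefficient of $\ve_1\cdots\ve_{j-1}$ in $\langle\eta,\bar y\rangle$. By definition this is $[\chi_1,\dots,\chi_{j-2},\chi,\chi']$.

At a non-silent prime outside $S\cup\Sigma$, all four cochains factor through the unramified quotient, and the invariant is $0$. Finally, let $D$ be a decomposition group at a silent prime $q\notin S$. By \eqref{eq:silent}, the cocycle $X'+\ve_j\eta$ is the coboundary on $D$ of some $u_D+\ve_ju'$. Thus $\eta=\chi'\cup u_D+\partial u'$ on $D$, and
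$$
\zeta|_D=\chi'\cup\Psi_D+\partial(u'\cup Y').
$$
As $\Psi_D$ is unramified, the invariant is $\Psi_D(\Frob_q)$ if $\chi'$ ramifies at $q$, and it is $0$ otherwise. Part (2) now follows from \eqref{eq:agree}.
\end{proof}

\section{Twists by products of large primes}\label{s:box}

Put $k=K-1$. Our goal in this section is the following estimate, in which the sets $\cQ_i$ are arbitrary.

\begin{theorem}\label{t:box}
Let $m$ be good and let $B^\delta\leq Q_1,\dots,Q_k\leq B$. Let $\cQ_i\subset[1,Q_i]$ be pairwise disjoint sets of silent primes not dividing $m$. Then the number of $(q_1,\dots,q_k)\in\prod_i\cQ_i$ with $r(mq_1\cdots q_k)\geq2$ is at most
$$
2^{3-K}\prod_i\#\cQ_i+O\big(Q_1\cdots Q_k\exp(-\cL^{2/3})\big).
$$
\end{theorem}

We begin by dividing $\prod_i\cQ_i$ into smaller product sets. First we partition each $\cQ_i$ according to square classes at the places of $S$, and we choose $\Sigma$ for each of the resulting products. Next we partition the factors according to square classes at $\Sigma$, and we choose $V$ for each product. At this stage $\chi_{qq'}\in\cX$ whenever $q,q'$ belong to the same factor. Lastly, we partition each factor by the equivalence relation $\theta(\chi_{qq'})=0$.

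We call the final products $\cC=\cC_1\times\dots\times\cC_k$ \emph{cells}. Since $\#S$ and $s$ are $O(\cL^{1/4})$, there are $\exp(O(\cL^{1/2}))$ cells. As $\mathbf q$ runs over a cell, the integer $d(\mathbf q)=mq_1\cdots q_k$ stays in one set $\cD$. Moreover, $\phi_{d(\mathbf q)}$ is constant modulo $4$, by \eqref{eq:theta}.

\subsection{A bilinear sum}

We require a standard form of the large sieve, and include its proof in order to track the uniformity. Here we view quadratic characters as primitive Hecke characters, with values in $\{0,\pm1\}$.

\begin{lemma}\label{lem:sieve}
Let $B^\delta\leq Q,Q'\leq B$ and let $M$ be a number field of degree $O(1)$. Let $\psi$ run over at most $Q$ distinct Hecke characters of $M$ of order at most $2$, and let $\fq$ run over at most $Q'$ prime ideals of norm at most $Q'$. Assume that the discriminant of $M$ and the norms of the conductors have modulus at most $\Delta$, where $\log\Delta\ll\cL^{5/4}$. Then for $|\alpha_\psi|,|\beta_\fq|\leq1$ we have
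$$
\sum_\psi\sum_\fq\alpha_\psi\beta_\fq\psi(\fq)\ll QQ'\exp(-c\cL^{3/4}).
$$
\end{lemma}

\begin{proof}
Let $h=\lceil C\cL^{1/4}\rceil$ for a large constant $C$, and put $T=(Q')^h$. The sum
$$
\sum_\fa\psi(\fa)\psi'(\fa)\exp(-\Nm\fa/T)
$$
is always $O(T(\log T)^{O(1)})$, since the number of ideals of a given norm is bounded by a divisor function. If $\psi\neq\psi'$ then it is $O(T^{1/2}\Delta^{O(1)})$, by Mellin inversion and the convexity bound on the critical line. This is $O(T/Q)$ when $C$ is large enough. The duality principle therefore yields
$$
\sum_\psi\Big|\sum_{\Nm\fa\leq T}c_\fa\psi(\fa)\Big|^2\ll T(\log T)^{O(1)}\sum_\fa|c_\fa|^2
$$
for arbitrary coefficients $c_\fa$. We apply this to the expansion of $(\sum_\fq\beta_\fq\psi(\fq))^h$, for which $\sum|c_\fa|^2\leq h!\,T$. By H\"older's inequality, the sum in the lemma is
$$
\ll Q^{1-1/(2h)}\big(h!\,T^2(\log T)^{O(1)}\big)^{1/(2h)}\ll h^{1/2}Q^{1-1/(2h)}Q'.
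$$
This suffices, since $Q\geq B^\delta$.
\end{proof}

\subsection{Cancellation over a cell}

As usual we write $e(z)=\exp(2\pi iz)$.

\begin{lemma}\label{lem:cancel}
Let $\cC$ be a cell, let $x,y\in U$ be linearly independent modulo $2$, and let $2\leq j\leq k$. Then
$$
\sum_{\mathbf q\in\cC}e\bigg(\frac{\langle\phi_{d(\mathbf q)}(x),y\rangle}{2^{j+1}}\bigg)\ll Q_1\cdots Q_k\exp(-c\cL^{3/4}).
$$
\end{lemma}

\begin{proof}
Fix $q_{j+1},\dots,q_k$ and denote the sum over the other variables by $\mathcal S$. We apply the Cauchy--Schwarz inequality once for each of $q_1,\dots,q_{j-2}$. This gives
$$
\bigg|\frac{\mathcal S}{Q_1\cdots Q_j}\bigg|^{2^{j-2}}
\leq\frac{1}{(Q_1\cdots Q_{j-2})^2}
\sum_{\substack{q_i^{(0)},q_i^{(1)}\in\cC_i\\ 1\leq i\leq j-2}}
\frac{1}{Q_{j-1}Q_j}\bigg|\sum_{q\in\cC_{j-1}}\sum_{q'\in\cC_j}e\Big(\frac{\Phi(q,q')}{2^{j+1}}\Big)\bigg|,
$$
where
$$
\Phi(q,q')=\sum_{\mathbf w\in\{0,1\}^{j-2}}(-1)^{w_1+\dots+w_{j-2}}
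F\big(d(q_1^{(w_1)},\dots,q_{j-2}^{(w_{j-2})},q,q',q_{j+1},\dots,q_k)\big).
$$
The terms with $q_i^{(0)}=q_i^{(1)}$ for some $i$ contribute $O(B^{-\delta})$. For the other terms, the characters $\chi_i$ attached to the products $q_i^{(0)}q_i^{(1)}$ are linearly independent. Lemma~\ref{lem:hecke} then supplies $M$ and $\cX_0$. Note that $\cC_{j-1}$ and $\cC_j$ are disjoint from $S'$.

Partition $\cC_{j-1}$ into at most $2^s$ classes, two primes being equivalent when the character attached to their product lies in $\cX_0$. Fix $q_0$ in one class and $q_0'\in\cC_j$. For $q$ in the class of $q_0$, it follows from \eqref{eq:diff} that
$$
\Phi(q,q')-\Phi(q_0,q')-\Phi(q,q_0')+\Phi(q_0,q_0')
\equiv2^j[\chi_1,\dots,\chi_{j-2},\chi_{qq_0},\chi_{q'q_0'}]\bmod{2^{j+1}}.
$$
Write $\psi_q$ for the character that Lemma \ref{lem:hecke} attaches to $\chi_{qq_0}$. Part (2) of that lemma gives
$$
e\Big(\frac{\Phi(q,q')}{2^{j+1}}\Big)=\alpha_q\beta_{q'}(-1)^{\psi_q(\Frob_{\fq'})},
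$$
for suitable $\alpha_q,\beta_{q'}$ of modulus $1$. Part (1) shows that the $\psi_q$ are distinct. The field cut out by $\psi_q$ has bounded degree over $\QQ$, and it ramifies only at $S\cup\Sigma$ and at $O(1)$ further primes up to $B$. By Lemma \ref{lem:aux}, the logarithm of its absolute discriminant is $O(\cL^{5/4})$. Hence Lemma \ref{lem:sieve} applies to each class. We conclude by summing over the classes and reducing $c$.
\end{proof}

\subsection{Proof of Theorem \ref{t:box}}

Fix a cell $\cC$ and put
$$
\mathcal E=Q_1\cdots Q_k\exp(-c\cL^{3/4}).
$$
We may assume that $s\geq1$, since otherwise $r(d(\mathbf q))=0$ throughout the cell. The map $U/4U\to V/4V$ induced by $\phi_{d(\mathbf q)}$ is constant on $\cC$. Let $n_0$ be the order of its kernel, which is also the order of $(\ker\phi_{d(\mathbf q)})[4]$. It follows from \eqref{eq:kernel} that
\begin{equation}\label{eq:large}
r(d(\mathbf q))\geq2\quad\Longrightarrow\quad\#\ker\phi_{d(\mathbf q)}\geq4^{K-2}n_0.
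\end{equation}

Let $3\leq n\leq K$. The elements of order $2^n$ in $U$ are the $2^{K-n}x$, where $x$ runs over the primitive elements of $U/2^nU$. Such an element lies in the kernel if and only if $\phi_{d(\mathbf q)}(x)\equiv0\bmod{2^n}$. Reducing modulo $4$, we see that at most $2^{s(n-2)}n_0$ values of $x$ can satisfy this anywhere on $\cC$.

Fix one of them, and choose a free complement $U'$ to a representative of $x$ in $U$. The number of $\mathbf q\in\cC$ with $\phi_{d(\mathbf q)}(x)\equiv0\bmod{2^n}$ is at most
$$
\frac{1}{2^{n(s-1)}}\sum_{y\in U'/2^nU'}\;\sum_{\mathbf q\in\cC}e\bigg(\frac{\langle\phi_{d(\mathbf q)}(x),y\rangle}{2^n}\bigg).
$$
We estimate the inner sum trivially for the $4^{s-1}$ elements $y$ of order at most $4$. Every other $y$ has the shape $2^{n-j-1}y'$, with $2\leq j\leq n-1$ and with $x,y'$ independent modulo $2$. Lemma \ref{lem:cancel} therefore bounds the last display by $2^{-(n-2)(s-1)}\#\cC+O(\mathcal E)$. Summing over $x$ and $n$, we obtain
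$$
\frac1{n_0}\sum_{\mathbf q\in\cC}\#\ker\phi_{d(\mathbf q)}
\leq\Big(1+\sum_{n=3}^K2^{n-2}\Big)\#\cC+O(2^{sK}\mathcal E)
\leq2^{K-1}\#\cC+O(2^{sK}\mathcal E).
$$
By \eqref{eq:large}, at most $2^{3-K}\#\cC+O(2^{sK}\mathcal E)$ points of $\cC$ have $r(d(\mathbf q))\geq2$. The theorem follows on summing over the $\exp(O(\cL^{1/2}))$ cells. \qed

\section{Counting the fibres}\label{s:count}

\subsection{Twists by norms}

We first show that almost all ideals of a quadratic field have enough large prime factors for Theorem \ref{t:box} to apply.

\begin{lemma}\label{lem:norms}
Let $E$ be admissible and let $L$ be $\QQ$ or a quadratic field. As $B\to\infty$, there are $o(B)$ non-zero ideals $\fa\subset\mathcal O_L$ with $\Nm\fa\leq B$ and $r(u\Nm\fa)\geq2$. This holds uniformly for non-zero integers $u$ with $|u|\leq B$ and $\omega(u)\leq\cL^{1/5}$.
\end{lemma}

\begin{proof}
Fix $K=k+1\geq3$ and a large number $\lambda$. In this proof the constants implied by $O$ and $\ll$ depend only on $L$, and $B$ is large in terms of $E,L,K$ and $\lambda$.

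An element of order $3$ in $\Gal(L(E[2])/\QQ)$ fixes $L$. Thus the silent primes that split completely in $L$ have positive density. For each of them we select one prime ideal $\fq$ of $L$ of norm $q$. By the Chebotarev density theorem we can choose constants $0<\delta=\delta_0<\dots<\delta_k=1/(2k)$ such that the set $\cP_i$ of these primes in $(B^{\delta_{i-1}},B^{\delta_i}]$ satisfies
$$
\lambda\leq\lambda_i\leq2\lambda,\quad\text{where }\lambda_i=\sum_{q\in\cP_i}\frac1q.
$$
Let $\omega_i(\fa)$ be the number of $q\in\cP_i$ with $\fq\mid\fa$. There are $\kappa T+O(T^{1/2})$ ideals of norm at most $T$, for some $\kappa>0$. Expanding the square therefore gives Tur\'an's estimate
$$
\sum_{\Nm\fa\leq B}(\omega_i(\fa)-\lambda_i)^2\ll\lambda B.
$$
After discarding $O(k^3B/\lambda)$ ideals, we may assume that $\omega_i(\fa)\geq(1-1/k)\lambda_i$ for every $i$. Then $\fa$ has at least $\frac14\prod_i\lambda_i$ factorisations
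\begin{equation}\label{eq:factor}
\fa=\fb\fq_1\cdots\fq_k\qquad(q_i\in\cP_i).
\end{equation}

We need the square-free part $m$ of $u\Nm\fb$ to be good and prime to the $q_i$. The mean value of $\omega(\Nm\fa)$ is $O(\log\cL)$. So, after discarding $o(B)$ ideals, we have $\omega(u\Nm\fa)\leq\cL^{1/4}$. Discarding $o(B)$ more, we may assume that no prime $q>B^\delta$ dividing $\Nm\fa$ satisfies $q^2\mid u\Nm\fa$.

Next let $z\in Z$ be non-zero. By \eqref{eq:inf} and Chebotarev's theorem, a positive density of primes $p\nmid2N_E$ split completely in $L(E[2])$ and have $z$ locally non-zero. For such $p$, each parity of $v_p(\Nm\fa)$ occurs with density at least $1/(2p)$, and these conditions are independent for different primes. The sum of $1/p$ diverges. Hence there is a finite set of such primes, independent of $u$ and $B$, which contains a prime with $v_p(u\Nm\fa)$ odd for all but $B/(\lambda\#Z)$ ideals. We discard the exceptions for each $z$. For the remaining ideals, $m$ is good and prime to $q_1\cdots q_k$ in every factorisation \eqref{eq:factor}.

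Cut each $\cP_i$ into $O(k\cL)$ pieces, each lying in an interval $((1+1/k)^{-1}Q_i,Q_i]$. For each $\fb$ with $m$ good, we apply Theorem \ref{t:box} to every product of pieces which meets the region $q_1\cdots q_k\leq B/\Nm\fb$, omitting any primes that divide $m$. Such a product has $Q_1\cdots Q_k\leq3B/\Nm\fb$, so the error terms add up to $o(B)$. The main terms add up to at most
$$
2^{3-K}\#\{(\fb,q_1,\dots,q_k):q_i\in\cP_i,\ q_1\cdots q_k\Nm\fb\leq3B\}\ll2^{-K}B\prod_i\lambda_i.
$$
Dividing by the number of factorisations, we find that the quantity in the lemma is
$$
O\big((2^{-K}+k^3/\lambda)B\big)+o(B).
$$
We finish by choosing first $K$ and then $\lambda$ to be large.
\end{proof}

\subsection{Proof of Theorem \ref{t:selmer}}

After multiplying $g$ by a square, we may assume that $Q(a,b)=b^2g(a/b)$ is an integral binary quadratic form. It has non-zero discriminant. There are $\gg H^2$ rational numbers of height at most $H$. It is therefore enough to show that $o(H^2)$ pairs $(a,b)\in\ZZ^2\cap[-H,H]^2$ have $Q(a,b)\neq0$ and $r(Q(a,b))\geq2$.

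Suppose first that $Q$ is a product of two integral linear forms. Their values $u,n\ll H$ determine $(a,b)$. All but $o(H)$ values of $u$ have $\omega(u)\leq(\log H)^{1/5}$. For each of these, Lemma \ref{lem:norms} with $L=\QQ$, applied to $\pm u$, shows that $r(un)\geq2$ for only $o(H)$ values of $n$.

Now suppose that $Q=A_0a^2+A_1ab+A_2b^2$ is irreducible, with discriminant $D$. Put $L=\QQ(\sqrt D)$, and let $\fa$ be the ideal generated by $\alpha=2A_0a+(A_1+\sqrt D)b$. Then $4A_0Q(a,b)=\pm\Nm\fa$, so that $\Nm\fa\ll H^2$ and $r(Q(a,b))=r(\pm A_0\Nm\fa)$.

Let $\epsilon>0$. If $|Q(a,b)|\geq\epsilon H^2$ then both conjugates of $\alpha$ have modulus $\gg\epsilon H$ and $\ll H$. Hence each ideal arises from $O_\epsilon(1)$ such pairs, and by Lemma \ref{lem:norms} they contribute $o(H^2)$. The upper density of the pairs with $|Q(a,b)|<\epsilon H^2$ tends to $0$ with $\epsilon$. \qed

\subsection{Proof of Theorem \ref{t:main}}

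The curve $E:y^2=x^3-4x^2+16$ has minimal model $y^2+y=x^3-x^2$, with discriminant $-11$ and conductor $11$. The cubic $x^3-4x^2+16$ has no rational root, so $E$ is admissible.

We use the standard formulae for the root number $W$ (see \cite{Roh}). The twist $E^{-11}$ has conductor $121$, and its reduction at $11$ is additive and potentially multiplicative. Thus $W(E^{-11})=-\big(\frac{-1}{11}\big)=1$. Let $t=a/b$ in lowest terms, and let $D$ be the discriminant of $\QQ(\sqrt{-(a^2+b^2)})$. Since $-1$ is not a square modulo $11$, we have $11\nmid D$. The curve $E^{11(1+t^2)}$ is the twist of $E^{-11}$ by $D<0$, whence
$$
W\big(E^{11(1+t^2)}\big)=\Big(\frac{D}{-121}\Big)W(E^{-11})=-1.
$$
Monsky \cite{Mon} has proved that $(-1)^{r(d)}=W(E^d)$ for every $d$. Hence $r(11(1+t^2))$ is odd for all $t\in\QQ$. By Theorem \ref{t:selmer} it is equal to $1$ for 100\% of $t$, and by Theorem~\ref{t:converse} each of these fibres has Mordell--Weil rank $1$. \qed

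\begin{thebibliography}{99}

\bibitem{BT} A. Burungale and Y. Tian, A rank-zero $2$-converse to the Gross--Zagier and Kolyvagin theorem. arXiv:2611.11566.

\bibitem{CS} J.W.S. Cassels and A. Schinzel, Selmer's conjecture and families of elliptic curves. \emph{Bull. London Math. Soc.} \textbf{14} (1982), 345--348.

\bibitem{CCH} B. Conrad, K. Conrad and H. Helfgott, Root numbers and ranks in positive characteristic. \emph{Adv. Math.} \textbf{198} (2005), 684--731.

\bibitem{KP} P. Koymans and C. Pagano, On Stevenhagen's conjecture. arXiv:2201.13424.

\bibitem{KL} D. Kriz and C. Li, Goldfeld's conjecture and congruences between Heegner points. \emph{Forum Math. Sigma} \textbf{7} (2019), e15.

\bibitem{KN} D. Kriz and A.C. Nordentoft, Horizontal $p$-adic $L$-functions. arXiv:2310.20678.

\bibitem{LMO} J.C. Lagarias, H.L. Montgomery and A.M. Odlyzko, A bound for the least prime ideal in the Chebotarev density theorem. \emph{Invent. Math.} \textbf{54} (1979), 271--296.

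\bibitem{LS} D. Loughran and C. Salgado, Rank jumps on elliptic surfaces and the Hilbert property. \emph{Ann. Inst. Fourier} \textbf{72} (2022), 617--638.

\bibitem{KS} B. Mazur and K. Rubin, Kolyvagin systems. \emph{Mem. Amer. Math. Soc.} \textbf{168} (2004), no.~799.

\bibitem{MR} B. Mazur and K. Rubin, Ranks of twists of elliptic curves and Hilbert's tenth problem. \emph{Invent. Math.} \textbf{181} (2010), 541--575.

\bibitem{Mon} P. Monsky, Generalizing the Birch--Stephens theorem. I. Modular curves. \emph{Math. Z.} \textbf{221} (1996), 415--420.

\bibitem{Mor} A. Morgan, Hasse principle for Kummer varieties in the case of generic $2$-torsion. arXiv:2309.02374.

\bibitem{OA} OpenAI, The Selmer converse for elliptic curves at every prime. Preprint, September 2026, \texttt{github.com/openai/math}.

\bibitem{Roh} D.E. Rohrlich, Variation of the root number in families of elliptic curves. \emph{Compositio Math.} \textbf{87} (1993), 119--151.

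\bibitem{Sal} C. Salgado, On the rank of the fibers of rational elliptic surfaces. \emph{Algebra Number Theory} \textbf{6} (2012), 1289--1314.

\bibitem{Sm0} A. Smith, Governing fields and statistics for $4$-Selmer groups and $8$-class groups. arXiv:1607.07860.

\bibitem{Sm1} A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II. arXiv:2207.05674, arXiv:2207.05143.

\bibitem{Sm2} A. Smith, The Birch and Swinnerton-Dyer conjecture implies Goldfeld's conjecture. arXiv:2503.17619.

\end{thebibliography}

\end{document}
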